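\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{op}[thm]{Open Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Particle trajectories in $2$D Euler flows]{Finite enstrophy is the threshold for uniqueness of particle trajectories in $2$D Euler flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A question going back to DiPerna and Lions asks when a Sobolev vector field has only one trajectory through almost every point. For solutions of the $2$D Euler equations with vorticity in $L^p$ the answer is known to be positive if $p>2$, and the range $p\le 2$ has remained open. We show that the threshold is exactly finite enstrophy. If the vorticity belongs to $L^1\cap L^2$, then almost every particle has a unique trajectory and vorticity spreads with finite speed, although the velocity may be unbounded. In every Orlicz class that does not force square integrability, there is an unforced, energy-conserving Lagrangian solution for which both conclusions fail.

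Both proofs have loose parallels in the work of Dom\'inguez and Spector on the DiPerna--Majda gap problem. For uniqueness, we show that the transport of vorticity prevents a tower of nested scales from following a moving barrier. For non-uniqueness, we attach a vortex of zero circulation to each cube of a Cantor construction. These vortices travel, and together they sweep a whole square into a null set.
\end{abstract}

\maketitle

\section{Introduction}

The vorticity $\omega$ and the velocity $u$ of an ideal incompressible fluid in the plane satisfy
\begin{equation}\label{Euler}
\partial_t\omega+\dv(u\omega)=0,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2}.
\end{equation}
For $\omega_0\in L^1\cap L^p$ with $p>1$, weak solutions with $\omega\in L^\infty(0,T;L^1\cap L^p)$ exist by the work of DiPerna and Majda \cite{DM}. (If $p<4/3$, the equations are understood in velocity form.) Since $\nabla u\in L^\infty(0,T;L^p)$, the theory of DiPerna and Lions \cite{DL} provides a unique measure-preserving flow $X_t$ of $u$. The solution is called \emph{Lagrangian} if
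\begin{equation}\label{Lag}
\omega(t,X_t(a))=\omega_0(a)\qquad\text{for every $t$ and a.e. }a .
\end{equation}
For $p\ge2$ every weak solution is Lagrangian \cite{DL,LMN}.

The flow $X_t$ selects one trajectory for almost every particle, but this does not exclude the existence of others. When $p\le2$ the velocity can be unbounded, so we first say what a trajectory is.

\begin{defn}\label{DefTraj}
A \emph{trajectory} is an absolutely continuous curve $\gamma$ such that
\[
\dot\gamma(t)=\int_{\R^2}K(\gamma(t)-y)\,\omega(t,y)\,dy
\]
for almost every $t$ at which the integral converges absolutely.
\end{defn}

Nothing is required at the remaining times, so the definition covers every way of assigning a velocity to the exceptional points. The curve $t\mapsto X_t(a)$ is a trajectory for a.e.\ $a$. The following result is a special case of theorems of Caravenna and Crippa \cite{CC} and of Bru\`e, Colombo and De Lellis \cite{BCD}.

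\begin{thm}\label{ThmKnown}
If $\omega_0\in L^1\cap L^p$ with $p>2$, or more generally if $\omega_0\in L^1\cap L^{2,1}$, then a Lagrangian solution has exactly one trajectory starting from almost every point.
\end{thm}

Here $L^{2,1}$ is the Lorentz space, and these assumptions make $u$ bounded. The question of almost everywhere uniqueness goes back to \cite[p.~546]{DL}. The critical exponent is left open in \cite{BCD}, and again in the study of Euler velocity fields in \cite{LRZ}. For the solutions above, the question takes the following form.

\begin{op}\label{OP}
What is the weakest integrability of the vorticity under which almost every particle of a $2$D Euler flow has a unique trajectory? Is finite enstrophy enough, and can one go below it?
\end{op}

\subsection{The main results} \hfill\\

We answer Open Problem \ref{OP} in two steps. The first is that finite enstrophy suffices.

\begin{thm}[Uniqueness in $L^2$]\label{ThmA}
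Let $\omega\in L^\infty(0,T;L^1\cap L^2)$ be a nonzero weak solution of \eqref{Euler}.
\begin{enumerate}[\rm(i)]
\item For almost every $a\in\R^2$, a trajectory which meets $t\mapsto X_t(a)$ at some time coincides with it. In particular, exactly one trajectory starts from $a$.
\item There is an absolute constant $C$ such that every trajectory satisfies
\begin{equation}\label{speed}
|\gamma(t)-\gamma(s)|\le C\Big(\|\omega_0\|_{L^2}|t-s|+\frac{\|\omega_0\|_{L^1}}{\|\omega_0\|_{L^2}}\Big).
\end{equation}
In particular, if $\supp\omega_0\subset B_R$, then $\supp\omega(t)\subset B_{C(R+\|\omega_0\|_{L^2}t)}$.
\end{enumerate}
\end{thm}

Here $B_R=B(0,R)$. Thus $\|\omega_0\|_{L^2}$ limits the mean speed of all particles, although it does not control $\|u\|_{L^\infty}$. The second step is that no weaker integrability will do.

\begin{thm}[Non-uniqueness below $L^2$]\label{ThmB}
Let $\Theta:[0,\infty)\to[0,\infty)$ satisfy $\Theta(0)=0$ and $\liminf_{s\to\infty}\Theta(s)/s^2=0$. There is a Lagrangian solution of \eqref{Euler} on $[0,1]$ with the following properties:
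\begin{itemize}
\item $\omega_0$ is compactly supported, $\int\Theta(|\omega_0|)<\infty$, and $\omega_0\in L^p$ for all $1\le p<2$;
\item $u$ is a limit in $C([0,1];L^2)$ of solutions with bounded vorticity, and it conserves the energy; for $t>0$ it is continuous and locally log-Lipschitz in $x$;
\item there is a compact null set $E$ such that every point of $[0,1]^2$ is the starting point of a trajectory ending in $E$; hence at least two trajectories start from almost every point of $[0,1]^2$;
\item the support of $\omega(t)$ is unbounded for every $t>0$.
\end{itemize}
\end{thm}

In this example the vorticity changes sign and the velocity is unbounded as $t\to0$. We do not decide what happens below $L^2$ if either feature is excluded. Also, Theorem \ref{ThmA} uses the Euler equations, and it makes no claim about general vector fields in $H^1$.

\subsection{Earlier contributions on the problem} \hfill\\

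\subsubsection{\textbf{General Sobolev fields}}
In the plane, divergence-free fields in $W^{1,p}$, $p<2$, with several trajectories from each point of a set of positive measure were constructed in \cite{BCD} by convex integration. See \cite{PS} for a set of full measure. Kumar \cite{Ku} gave an explicit continuous example in which a null Cantor set is spread over a cube. We borrow from him this way of detecting non-uniqueness. None of these fields is required to solve an equation of motion. Recent work on the related uniqueness problem for the continuity equation includes \cite{ABRV,CS}.

\subsubsection{\textbf{Velocity fields of fluids}}
For Leray solutions of the $3$D Navier--Stokes equations, almost everywhere uniqueness is due to Robinson and Sadowski \cite{RS} and Galeati \cite{Ga}. The latter proof uses viscosity to reach the Lorentz class of \cite{BCD}. The closest negative result is that of L\"u, R\"ockner and Zhu \cite{LRZ}. By convex integration they obtain, for each $p<2$, weak Euler solutions with non-unique trajectories and $u\in L^1_tW^{1,p}_x$. That bound is only integrable in time, and the solutions are not shown to satisfy \eqref{Lag}. Solutions of \eqref{Euler} with unbounded vorticity are themselves not unique \cite{Ch,Co,HQSZ}, and Theorem \ref{ThmA} applies to each of them separately.

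\subsubsection{\textbf{Spreading of vorticity}}
The confinement estimates of Marchioro \cite{Ma} for bounded nonnegative vorticity were refined in \cite{ISG} and extended to $p>2$ in \cite{LN}. For $p\le2$, Hounie, Lopes Filho and Nussenzveig Lopes \cite{HLN} estimated the amount of vorticity outside a large ball. To our knowledge it was not known whether the support stays bounded in that range.

\subsubsection{\textbf{The sparse construction of Dom\'inguez and Spector}}
Building on \cite{DMi}, Dom\'inguez and Spector \cite{DS} determined the decay of $|\omega|(Q)$ that excludes concentration of energy. Their argument has two parts. The borderline quantity is a sum over \emph{towers} of nested cubes, which diverges although each term is small. The extremal flow is then built by placing a tiny vortex patch of zero circulation in every cube of a Cantor generation. A sum over nested scales also appears in the proof of Theorem \ref{ThmA}, and Cantor generations of vortices of zero circulation in that of Theorem \ref{ThmB}.

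\subsection{Details about the proofs} \hfill\\

\subsubsection{\textbf{The main obstacles}}
Theorem \ref{ThmKnown} rests on an inequality $|u(x)-u(y)|\le g(x)|x-y|$, which fails when $u$ is unbounded. The reason is a tower. The velocity at $x$ is controlled by $\sum_j2^j\int_{B(x,2^{-j})}|\omega|$, and finite enstrophy makes the terms of this series square summable, but not summable.

The vortices of \cite{DS} are steady and have compactly supported velocity, so they cannot take a particle from one cube to another. We use dipoles instead. A dipole of size $d$ and speed $V$ has $L^p$ norm of order $Vd^{2/p-1}$, provided that its cores are comparable to $d$. It is therefore not a pair of point vortices, and it must survive about $V/d$ turnovers in the field of the other dipoles. The stability theory of \cite{BLN} assumes odd symmetry, which is not available here; see also \cite{ACJQ} for recent progress on dipole stability.

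\subsubsection{\textbf{Strategy of the proofs}}
For Theorem \ref{ThmA} we surround a particle by an expanding circle, which outruns the fluid next to it. Vorticity is transported, so it crosses each level of the tower around this circle only briefly. The tower sum then becomes integrable in time, and the circle expands slowly. The flux computation resembles Kato's local smoothing estimate \cite{Ka} and the arguments of \cite{Ma,ISG}.

For Theorem \ref{ThmB} we assign to each dyadic cube a dipole, which carries a particle from that cube to a tiny disc attached to its parent. Smaller cubes are served earlier, by faster dipoles. Fast dipoles were used for a different purpose in \cite{BCK}. Ours are the travelling patches of Hmidi and Mateu \cite{HM}. We control them by Arnold's energy method, in the spirit of \cite{WP,Me}, with a correction for the slow change of their shape. The carried particle is found by an argument of Wa\.zewski type.

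\subsection{Interpretation in terms of conserved quantities} \hfill\\

Lagrangian solutions conserve $\int\Theta(|\omega|)$. Consider those with compactly supported initial vorticity in some $L^p$, $p>1$. For Borel $\Theta\geq0$ with $\Theta(0)=0$, the two theorems give
\[
\int\Theta(|\omega_0|)<\infty\ \text{ guarantees a.e.\ uniqueness}\iff\liminf_{s\to\infty}\frac{\Theta(s)}{s^2}>0 .
\]
The same condition characterizes the persistence of compact support.

\subsection{Organization of the paper} \hfill\\

Section \ref{SecA} proves Theorem \ref{ThmA} and Section \ref{SecB} proves Theorem \ref{ThmB}. The two sections are independent. The letter $C$ denotes absolute constants.

\section{Proof of Theorem \ref{ThmA}}\label{SecA}

\subsection{A crossing estimate}
Both assertions follow from one local statement. On a time interval $J=[t_0,t_1]$, consider a scalar $w$, a vector field $v$ and a function $g(t)\ge1$ such that:
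\begin{enumerate}
\item[(H1)] $w$ is constant along a measure-preserving flow of $v$;
\item[(H2)] $\|w(t)\|_{L^2(B_8)}\le g(t)$, and in $B_5$ we have $v=K*(w\1_{B_8})+v'$ with $|v'|\le g(t)$;
\item[(H3)] $\int_{B_3}|w(t)|^{3/2}\le M$ for all $t\in J$.
\end{enumerate}
Trajectories of $v$ are understood as in Definition \ref{DefTraj}. By (H2), $\|v(t)\|_{L^8(B_5)}\le Cg(t)$. By (H1), for Borel functions $\beta$ and test functions $\varphi$,
\begin{equation}\label{renorm}
\frac{d}{dt}\int\varphi\,\beta(w)=\int(\partial_t\varphi+v\cdot\nabla\varphi)\,\beta(w)
\end{equation}
whenever the terms are absolutely integrable.

\begin{prop}\label{PropCross}
For each $M$ there is $\varepsilon(M)>0$ with the following property. If {\rm(H1)--(H3)} hold and $\int_Jg^2\le\varepsilon(M)$, then no trajectory $y$ of $v$ satisfies $|y(t_0)|=1$, $|y(t_1)|=2$ and $1\le|y|\le2$ on $J$.
\end{prop}

The proof occupies the next three subsections.

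\subsection{The tower around a circle}
Let $\lambda\ge1$ be a constant to be chosen, and put $\mu(t)=\lambda+g(t)$. Fix a smooth $\eta:\R\to[0,1]$ which equals $1$ for $1\le|s|\le2$ and is supported in $\frac12\le|s|\le4$. For $j\ge3$ and $R\in[1,2]$ define
\begin{gather*}
r_j=2^{-j},\qquad \eta_j(s)=r_j^{-1}\eta(s/r_j),\qquad \beta_j(s)=|s|\,\1_{\{|s|>\lambda2^{j/2}\}},\\
c_j(t,R)=\int\eta_j(|y|-R)\,\beta_j(w(t,y))\,dy,\qquad
I_j(t,x)=\int_{|x-y|\le r_j/4}\frac{|w(t,y)|}{|x-y|}\,dy .
\end{gather*}
Write $d_R(x)=\big||x|-R\big|$. By (H2), $|v|$ is bounded in $B_5$ by
\[
P(t,x)=g(t)+\frac1{2\pi}\int_{B_8}\frac{|w(t,y)|}{|x-y|}\,dy .
\]

\begin{lem}\label{LemTower}
There is an absolute constant $C_0$ such that
\begin{align}
P(t,x)&\le C_0\mu(t)+\sum_{i\ge3}c_i(t,R)&&\text{if }|x|=R,\label{on}\\
P(t,x)&\le C_0\mu(t)+\sum_{i=3}^jc_i(t,R)+I_j(t,x)&&\text{if }d_R(x)\le4r_j.\label{near}
\end{align}
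\end{lem}

\begin{proof}
We use the elementary fact that $\{d_R<h\}$ meets any disc of radius $s$ in a set of area at most $Chs$. To prove \eqref{near}, split the integral in $P$ into three parts.

The points with $|x-y|\le r_j/4$ contribute at most $I_j$.

On the set where $|x-y|>r_j/4$ and $d_R(y)<16r_j$, the integral of $|x-y|^{-2}$ is bounded, as one sees by summing over dyadic values of $|x-y|$. By the Cauchy--Schwarz inequality this set contributes at most $Cg$.

On the remaining set, $|x-y|\ge d_R(y)/2$. The points with $d_R(y)\ge\frac14$ contribute at most $Cg$. The others lie in the shells $\Sigma_i=\{r_i\le d_R<2r_i\}$ with $3\le i\le j$. In $\Sigma_i$, the points where $|w|>\lambda2^{i/2}$ contribute at most $c_i$. The rest of $\Sigma_i$ contributes at most
\[
\lambda2^{i/2}\int_{\Sigma_i\cap\{|x-y|\ge r_i/2\}}\frac{dy}{|x-y|}\le C\lambda\,i\,2^{-i/2},
\]
which is summable in $i$. This proves \eqref{near}.

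If $|x|=R$, then $|x-y|\ge d_R(y)$ for all $y$. The last argument, applied to all shells, gives \eqref{on}.
\end{proof}

\subsection{Construction of the barrier}
Suppose that a trajectory $y$ as in Proposition \ref{PropCross} exists, and let $\varrho=|y|$. For $n\ge3$ put
\[
h_n(t,R)=(C_0+2)\mu(t)+\sum_{j=3}^nc_j(t,R),\qquad p_n(t)=\big(\dot\varrho(t)-h_n(t,\varrho(t))\big)_+ .
\]
Then $p_n\le|\dot\varrho|$, and $p_n\to0$ almost everywhere. Indeed, if $P(t,y(t))<\infty$, then $\dot\varrho\le P(t,y(t))$ and \eqref{on} applies. Otherwise \eqref{on} shows that $h_n(t,\varrho(t))\to\infty$. Hence
\begin{equation}\label{pn}
\int_Jp_n\to0\qquad\text{as }n\to\infty .
\end{equation}

The function $h_n$ is Lipschitz in $R$, with a constant that is integrable in time. Let $f$ be the solution of
\[
\dot f=h_n(t,f)+p_n(t),\qquad f(t_0)=1,
\]
stopped when it reaches $2$. It is increasing. Since $\dot\varrho\le h_n(t,\varrho)+p_n$, the comparison principle gives $\varrho\le f$. Thus $f$ reaches $2$ at some time $t_*\le t_1$.

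\subsection{Vorticity crosses each level of the tower only briefly}
For $3\le j\le n$ let $\phi_j(s)=\int_s^\infty\eta_j$, so that $0\le\phi_j\le7$, and let
\[
\Phi_j(t)=\int\phi_j(|x|-f(t))\,\beta_j(w(t,x))\,dx .
\]
The integrand is supported in $B_3$, and $\beta_j(s)\le(\lambda2^{j/2})^{-1/2}|s|^{3/2}$. By (H3),
\begin{equation}\label{mass}
0\le\sum_{j=3}^n\Phi_j(t)\le CM .
\end{equation}
On the support of $\eta_j(|x|-f)$, estimate \eqref{near} gives
\[
\dot f-|v|\ge2\mu-I_j\ge\mu-I_j^2/\mu .
\]
Therefore, by \eqref{renorm},
\begin{align*}
\dot\Phi_j&=\int\eta_j(|x|-f)\Big(\dot f-v\cdot\frac x{|x|}\Big)\beta_j(w)\,dx\\
&\ge\mu\,c_j(t,f)-\frac1{\mu r_j}\int_{\{r_j/2\le d_f\le4r_j\}}I_j^2\,|w|\,dx .
\end{align*}
Let $e_j(t)$ be the $L^2$ norm of $w$ on $\{r_j/4\le d_f\le5r_j\}$. These sets lie in $B_3$ and have bounded overlap, so $\sum_je_j^2\le Cg^2$. The kernel $|x|^{-1}\1_{\{|x|\le r_j/4\}}$ has $L^{4/3}$ norm $Cr_j^{1/2}$. By Young's inequality, the $L^4$ norm of $I_j$ on the domain of the last integral is at most $Cr_j^{1/2}e_j$. That integral is therefore at most $Cr_je_j^3$. Since $\mu\ge\lambda$ and $\mu\ge g$, summation gives
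\[
\sum_{j=3}^n\dot\Phi_j\ge\lambda\sum_{j=3}^nc_j(t,f)-Cg^2 .
\]
Assume that $\int_Jg^2\le\varepsilon\le1$. Integrating and using \eqref{mass}, we obtain
\[
\int_{t_0}^{t_*}\sum_{j=3}^nc_j(t,f(t))\,dt\le\frac{C(M+1)}{\lambda}.
\]
Since $g\ge1$, we also have $\int_J\mu\le2\lambda\varepsilon$. Hence
\[
1=\int_{t_0}^{t_*}\dot f\le C\lambda\varepsilon+\frac{C(M+1)}\lambda+\int_Jp_n .
\]
Choose $\lambda$ large in terms of $M$, then $\varepsilon$ small, and let $n\to\infty$. By \eqref{pn} we reach a contradiction, and Proposition \ref{PropCross} is proved.

\subsection{Almost every particle has a unique trajectory}
The solution is Lagrangian, and $\nabla u\in L^\infty(0,T;L^2)$. For $\delta>0$ and a.e.\ $a$, put
\[
w(t,y)=\omega(t,X_t(a)+\delta y),\qquad v(t,y)=\delta^{-1}\big(u(t,X_t(a)+\delta y)-\dot X_t(a)\big).
\]
Then (H1) holds. The field $v'=v-K*(w\1_{B_8})$ is harmonic in $B_8$, so
\[
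\|v'\|_{L^\infty(B_5)}\le C\|v\|_{L^2(B_8)}+C\|w\|_{L^2(B_8)}\le C\|\nabla v\|_{L^2(B_8)}+C\Big|\fint_{B_8}v\Big| .
\]
For a.e.\ $t$, the point $X_t(a)$ is a Lebesgue point of $u(t)$. The last average is then at most $C\mathcal M|\nabla u|(t,X_t(a))$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. Thus (H2) holds with
\[
g=g_\delta(t,a)=1+C\Big(\fint_{B(X_t(a),8\delta)}|\nabla u(t)|^2\Big)^{1/2}+C\mathcal M|\nabla u|(t,X_t(a)).
\]

As $\delta\to0$, the averages of $|\nabla u|^2$ over $B(x,8\delta)$ converge to $|\nabla u|^2$ in $L^1((0,T)\times\R^2)$. Moreover, $\mathcal M|\nabla u|\in L^2((0,T)\times\R^2)$. Since the flow preserves measure, there is a sequence $\delta_k\to0$ such that, for a.e.\ $a$,
\begin{equation}\label{UI}
\{g_{\delta_k}(\cdot,a)^2\}_k\ \text{ is bounded and uniformly integrable in }L^1(0,T).
\end{equation}
Fix such a point $a$.

To check (H3), take a cutoff $\chi\ge0$ supported in $B_5$ and equal to $1$ on $B_3$. Let $N(t)=\int\chi^2|w|^{3/2}$. By \eqref{renorm} and H\"older's inequality,
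\[
|\dot N|\le C\int\chi|w|^{3/2}|v|\le CN^{1/2}\|w\|_{L^2(B_5)}^{3/4}\|v\|_{L^8(B_5)}\le CN^{1/2}g^{7/4}.
\]
Also $N^{1/2}\le Cg^{3/4}$. It follows that
\[
\sup_{[0,T]}N^{1/2}\le\frac CT\int_0^Tg^{3/4}+C\int_0^Tg^{7/4}.
\]
By \eqref{UI}, (H3) holds on $[0,T]$ with a constant $M$ independent of $k$.

Suppose now that a trajectory $\gamma$ meets $X_\cdot(a)$ but does not coincide with it. The hypotheses (H1)--(H3) are invariant under time reversal. We may thus assume that $|\gamma(t)-X_t(a)|$ vanishes at some time $t^*$ and is positive on an interval $(t^*,t^*+\tau)$. For large $k$ there is an interval $J_k$ on which this distance passes from $\delta_k$ to $2\delta_k$ while staying between these values, and $|J_k|\to0$. By \eqref{UI}, $\int_{J_k}g_{\delta_k}^2\to0$. This contradicts Proposition \ref{PropCross} for $y=(\gamma-X_\cdot(a))/\delta_k$, and proves (i).

\subsection{Particles travel with finite speed}
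By the scalings of \eqref{Euler} we may assume that $\|\omega_0\|_{L^1}=\|\omega_0\|_{L^2}=1$. Given a trajectory $\gamma$ and a time $s$, take $w=\omega(t,\gamma(s)+\cdot)$ and $v=u(t,\gamma(s)+\cdot)$. Then (H1)--(H3) hold with $g\equiv1$ and $M=1$. By Proposition \ref{PropCross}, $\gamma$ cannot reach distance $2$ from $\gamma(s)$ within time $\varepsilon(1)$. Hence $|\gamma(t)-\gamma(s)|\le2+2|t-s|/\varepsilon(1)$, which is \eqref{speed}. The statement on supports follows from \eqref{Lag} and the inequality $\|\omega_0\|_{L^1}\le\sqrt\pi R\|\omega_0\|_{L^2}$. \qed

\section{Proof of Theorem \ref{ThmB}}\label{SecB}

We identify $\R^2$ with $\mathbb C$ and write $G=\frac1{2\pi}\log|\cdot|$, so that $K=\nabla^\perp G$. For bounded, compactly supported vorticity, solutions of \eqref{Euler} are global and unique, and their velocity is log-Lipschitz \cite{Yu}.

\subsection{Construction of travelling pairs of patches}
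A \emph{pair} is a vorticity $\1_{z_++S_+}-\1_{z_-+S_-}$, where $S_\pm\subset B_2$ have area $\pi$ and barycentre $0$, and $q=z_+-z_-$ satisfies $|q|\ge5$. Its centre is $Z=(z_++z_-)/2$. For $s=\pm$ and $f=(f_+,f_-)$, put
\[
\psi_s[f](y)=\int G(y-y')f_s(y')\,dy'-\int G(sq+y-y')f_{-s}(y')\,dy'.
\]
The velocity of the pair at $z_s+y$ is $s\nabla^\perp\psi_s[\1_S](y)$. Its mean over either patch is
\[
U(q,S)=-\frac1\pi\iint_{S_+\times S_-}K(q+y-y')\,dy\,dy'=-\pi K(q)+O(|q|^{-2}).
\]
The next lemma is essentially the result of \cite{HM}. We include a proof because we need smooth dependence on $q$.

\begin{lem}\label{LemPair}
For large $|q|$ there are periodic functions $\rho^q_\pm\in C^{3,1/2}$, depending smoothly on $q$ and tending to $0$ as $|q|\to\infty$, such that the sets
\[
S^q_s=\{re^{i\vartheta}:r^2<1+2\rho_s^q(\vartheta)\}
\]
form a pair with the following property. With $U(q)=U(q,S^q)$ and suitable constants $k_s(q)$, the function
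\[
\phi^q_s(y)=\psi_s[\1_{S^q}](y)+s\,U(q)^\perp\cdot y-k_s(q)
\]
vanishes on $\partial S_s^q$. Moreover, $U(e^{i\alpha}q)=e^{i\alpha}U(q)\neq0$.
\end{lem}

\begin{proof}
Let $\rho_\pm\in C^{3,1/2}$ be small and of mean zero. Put $Y_s=\sqrt{1+2\rho_s}\,e^{i\vartheta}$, and let $S_s$ be the enclosed set, which has area $\pi$. We solve
\[
\partial_\vartheta\big(\psi_s[\1_S](Y_s)+sU_s^\perp\cdot Y_s\big)=0,\qquad\int_{S_s}y\,dy=0
\]
for $(\rho_\pm,U_\pm)$, with parameter $1/q$. The velocity induced by $S_s$ on its own boundary is
\[
-\int_0^{2\pi}G\big(Y_s(\vartheta)-Y_s(\vartheta')\big)\,Y_s'(\vartheta')\,d\vartheta' .
\]
The divided difference $(Y_s(\vartheta)-Y_s(\vartheta'))/(e^{i\vartheta}-e^{i\vartheta'})$ is a bounded linear map of $Y_s\in C^{3,1/2}$ into $C^{2,1/2}$, and it is close to $1$. So this velocity depends smoothly on $\rho_s$, with values in $C^{2,1/2}$. The velocity induced by the other patch is smooth in $(\rho_\pm,1/q)$ and vanishes at $1/q=0$.

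Convolution with $G(e^{i\vartheta}-1)$ multiplies the Fourier mode $m\ne0$ by $-1/(2|m|)$. Hence, at $(\rho,U,1/q)=0$, the linearization of the first equation in $\rho_s$ is the multiplier $\frac i2(m-\operatorname{sgn}m)$. This is an isomorphism from $C^{3,1/2}$ to $C^{2,1/2}$ on the modes $|m|\ge2$. The unknown $U_s$ accounts for the modes $\pm1$ of the first equation, and the second equation determines the modes $\pm1$ of $\rho_s$. The implicit function theorem gives a locally unique solution, which is therefore equivariant under rotations. Finally, $\psi_s[\1_S]+sU_s^\perp\cdot y$ is constant on $\partial S_s$, so its gradient has mean zero on $S_s$. This gives $U_s=U(q,S^q)$.
\end{proof}

These \emph{travelling pairs} move rigidly with velocity $U(q)$. Since the boundaries are smooth, $\nabla_y\phi^q_s$ is Lipschitz on $B_2$. So is $\nabla_q\phi^q_s$, which is a single layer potential plus a smooth function. As $|q|\to\infty$, $\phi_s^q$ converges in $C^1(B_2)$ to the function equal to $(r^2-1)/4$ for $r\le1$ and to $\frac12\log r$ for $r\ge1$.

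\subsection{The energy is coercive near a travelling pair}
For small $\kappa>0$ and large $|q|$, the \emph{collar} $\mathcal A_s^q=\{y\in B_2:|\phi_s^q|\le\kappa\}$ is a thin neighbourhood of $\partial S^q_s$. On it, $|\phi_s^q|$ is comparable to the distance to $\partial S_s^q$.

\begin{lem}\label{LemCoer}
There are $\kappa>0$ and $L\ge10$ with the following property. Let $\big||q|-L\big|\le1$, and let $S$ be a pair such that $\xi_s=\1_{S_s}-\1_{S^q_s}$ is supported in $\mathcal A_s^q$. Put $N^2=\sum_s\int\phi_s^q\xi_s=\sum_s\int|\phi_s^q||\xi_s|$. Then
\[
\|\xi\|_{L^1}\le CN,\qquad\frac12\sum_s\int\xi_s\,\psi_s[\xi]\ge-\frac34N^2 .
\]
\end{lem}

\begin{proof}
Let $o(1)$ refer to the limit $\kappa\to0$, $L\to\infty$. Put
\[
h_s(\vartheta)=\int\xi_s\,r\,dr,\qquad n_s(\vartheta)=\int|\xi_s|\,r\,dr,\qquad\zeta=\tfrac12(r^2-1)-\rho_s^q(\vartheta).
\]
On the collar, $\phi_s^q=(\frac12+o(1))\zeta$. Moreover, $|\xi_s|\le1$ and $\xi_s$ has the sign of $\zeta$. If $h^\pm$ are the masses of the positive and negative parts of $\xi_s$ on a ray, then $\int\zeta\xi_s\,d\zeta\ge\frac12((h^+)^2+(h^-)^2)$. Consequently
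\begin{equation}\label{bath}
N^2\ge\big(\tfrac14-o(1)\big)\sum_s\|h_s\|_{L^2}^2,\qquad\sum_s\|n_s\|_{L^2}^2\le9N^2 .
\end{equation}
The first assertion follows.

For $y,y'$ in the collar, we have $|y-y'|^2=(r-r')^2+rr'|e^{i\vartheta}-e^{i\vartheta'}|^2$ with $r,r'=1+o(1)$. Thus $|G(y-y')-G(e^{i\vartheta}-e^{i\vartheta'})|$ is bounded by a function of $\vartheta-\vartheta'$ whose $L^1$ norm is $o(1)$. It follows that
\[
\iint G(y-y')\xi_s\xi_s=\iint G(e^{i\vartheta}-e^{i\vartheta'})h_sh_s+o(1)\|n_s\|_{L^2}^2 .
\]
Since $\int\xi_s=0$ and $\int y\,\xi_s=0$, the function $h_s$ has mean zero, and its modes $\pm1$ are $o(1)\|n_s\|_{L^2}$. The multiplier $-1/(2|m|)$ is at least $-1/4$ for $|m|\ge2$. Hence
\[
\frac12\iint G(y-y')\xi_s\xi_s\ge-\frac18\|h_s\|_{L^2}^2-o(1)N^2 .
\]
The interaction between $\xi_+$ and $\xi_-$ is $O(L^{-1})\|\xi\|_{L^1}^2$, again because $\int\xi_s=0$. By \eqref{bath}, the total is at least $-(\frac12+o(1))N^2$.
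\end{proof}

From now on $\kappa$ and $L$ are fixed, and they count as absolute constants.

\subsection{A travelling pair survives in a weak external field}

\begin{lem}\label{LemSurv}
There is $c_0>0$ with the following property. Let $F$ be bounded, divergence-free and log-Lipschitz. Let $\omega$ solve
\[
\partial_t\omega+\dv\big((K*\omega+F)\,\omega\big)=0\quad\text{on }[0,\mathcal T],
\]
starting from a travelling pair with $|q(0)|=L$. Let $Z(t)$ be the midpoint of the barycentres of the two patches, and let $\|\cdot\|_t$ be the supremum norm on $B(Z(t),2L)$. Assume that $\sigma\le c_0$, $\sigma\mathcal T\le c_0$ and
\[
\|F\|_t\le1,\qquad\|\nabla F\|_t\le\sigma,\qquad\int_0^{\mathcal T}\big(\|\nabla^2F\|_t+\|\partial_t\nabla F\|_t\big)\,dt\le\sigma .
\]
Then $\omega(t)$ is a pair supported in $B(Z(t),L)$, and
\begin{equation}\label{Zdot}
|\dot Z(t)-U(q(0))|\le\|F\|_t+C\sigma+C\int_0^t\|\nabla F\|_{t'}\,dt' .
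\end{equation}
\end{lem}

\begin{proof}
We work on the maximal interval on which $\big||q|-L\big|\le1$ and $\partial S_s\subset\mathcal A_s^q$, where $q=q(t)$, and we improve these bounds. On this interval $\xi_s=\1_{S_s}-\1_{S_s^q}$ is supported in the collar, because $|S_s|=\pi$. So Lemma \ref{LemCoer} applies. Put
\[
m(t)=\|\nabla^2F\|_t+\|\partial_t\nabla F\|_t+\sigma^2,\qquad\text{so that}\quad\int_0^{\mathcal T}m\le2\sigma .
\]

\emph{Step 1: the centres.} Let $\bar F_s$ be the mean of $F$ over the patch $z_s+S_s$. Then $\dot z_s=U(q,S)+\bar F_s$ and $\dot q=\bar F_+-\bar F_-$. The derivative of $\bar F_s$ is the mean of $\partial_tF+(K*\omega+F)\cdot\nabla F$ over the patch. In the second term we may replace $\nabla F$ by $\nabla F(Z)$, at the cost of $C\|\nabla^2F\|_t$. The mean of that term then becomes $\dot z_s\cdot\nabla F(Z)$. Subtracting the two identities gives
\begin{equation}\label{qdot}
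|\dot q|\le C\|\nabla F\|_t,\qquad|\ddot q|\le Cm .
\end{equation}

\emph{Step 2: the shapes.} Let $\varphi_s$ be the stream function of $F(z_s+y)-F(z_s)$ which vanishes at $y=0$. The set $S_s$ is transported by
\begin{equation}\label{shapevel}
\nabla^\perp\big(s\phi^q_s+s\psi_s[\xi]+\varphi_s\big)+b_s,\qquad b_s=U(q)-U(q,S)+F(z_s)-\bar F_s ,
\end{equation}
and $|b_s|\le C(N+\sigma)$.

Let $\chi_s$ be the primitive in $\vartheta$, with mean zero, of $-\dot q\cdot\nabla_q\rho^q_s$, multiplied by a radial cutoff which vanishes near $0$ and equals $1$ for $r\ge\frac12$. Then the reference set $S_s^{q(t)}$ is transported by $\nabla^\perp\chi_s$. Define
\[
W_s=s(\varphi_s-\chi_s),\qquad\Lambda_s=\phi_s^q+\psi_s[\xi]+W_s .
\]
By \eqref{qdot}, on $B_2$ we have $\|\chi_s\|_{C^2}+\|W_s\|_{C^1}\le C\sigma$ and $|\partial_tW_s|\le Cm$. The field \eqref{shapevel} equals $s\nabla^\perp\Lambda_s+\nabla^\perp\chi_s+b_s$. Therefore
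\begin{equation}\label{xieq}
\partial_t\xi_s+\dv(\xi_s\nabla^\perp\chi_s)=-\dv\big(\1_{S_s}(s\nabla^\perp\Lambda_s+b_s)\big).
\end{equation}

\emph{Step 3: the corrected energy.} Consider
\[
\mathcal E=\sum_s\int\Big(\phi_s^q+W_s+\frac12\psi_s[\xi]\Big)\xi_s .
\]
Then $\mathcal E(0)=0$, and $\mathcal E\ge\frac14N^2-C\sigma N$ by Lemma \ref{LemCoer}. The variation of $\mathcal E$ with respect to $\xi_s$ is $\Lambda_s$. Write $\mathcal D_s=\partial_t+\nabla^\perp\chi_s\cdot\nabla$. From \eqref{xieq} and $\nabla\Lambda_s\cdot\nabla^\perp\Lambda_s=0$ we get
\begin{align*}
\dot{\mathcal E}={}&\sum_s\int\xi_s\,\mathcal D_s(\phi^q_s+W_s)+\sum_s\int\xi_s\nabla^\perp\chi_s\cdot\nabla\psi_s[\xi]\\
&-\iint\dot q\cdot\nabla G(q+y-y')\,\xi_+(y)\,\xi_-(y')+\sum_sb_s\cdot\int_{S_s}\nabla\Lambda_s .
\end{align*}

The function $\mathcal D_s\phi^q_s$ vanishes on $\partial S_s^q$ and has Lipschitz constant at most $C\sigma$. So $|\mathcal D_s\phi_s^q|\le C\sigma|\phi_s^q|$ on the collar. Also $|\mathcal D_sW_s|\le Cm$. The first term is thus at most $C\sigma N^2+CmN$.

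The second and third terms are at most $C\sigma\|\xi\|_{L^1}^2$. For the self-interaction this follows by symmetrization, since
\[
\big|\nabla G(y-y')\cdot\big(\nabla^\perp\chi_s(y)-\nabla^\perp\chi_s(y')\big)\big|\le C\sigma .
\]

For the last term, recall that $S_s$ and $S_s^q$ have barycentre $0$ at all times. Multiplying \eqref{xieq} by $y$ and integrating, we find
\[
s\int_{S_s}\nabla^\perp\Lambda_s=-\pi b_s-\int\xi_s\nabla^\perp\chi_s .
\]
We take the scalar product with $b_s^\perp$, which eliminates $\pi b_s$. The last term is then at most $C(N+\sigma)\sigma N$.

Altogether $|\dot{\mathcal E}|\le C\sigma N^2+CmN$. For $\bar N=\sup_tN$ this gives $\bar N^2\le C\sigma\bar N+C\sigma\mathcal T\bar N^2$. If $c_0$ is small, we conclude that
\begin{equation}\label{Nsmall}
N\le C\sigma .
\end{equation}

\emph{Step 4: no filament leaves the collar.} Let $y\in\mathcal A^q_s$ satisfy $|\phi_s^q(y)|\ge\kappa/2$. We claim that $|\nabla\psi_s[\xi](y)|\le CN$. The function $\xi_{-s}$, and the part of $\xi_s$ lying in $\{|\phi_s^q|\le\kappa/4\}$, are at a fixed distance from $y$, so they contribute at most $C\|\xi\|_{L^1}$. The rest of $\xi_s$ is supported on a set of area at most $4N^2/\kappa$, and it contributes at most a constant times the square root of this area.

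Now let $y(t)\in\partial S_s(t)$ be a boundary particle, so that $\phi_s^q(y(0))=0$. By \eqref{shapevel}, \eqref{qdot} and \eqref{Nsmall},
\[
\Big|\frac d{dt}\phi_s^{q(t)}(y(t))\Big|\le C\sigma\qquad\text{whenever }|\phi_s^{q(t)}(y(t))|\ge\kappa/2 .
\]
Hence $|\phi_s^q|\le\kappa/2+Cc_0<\kappa$ on $\partial S_s$. Likewise $|q-q(0)|\le Cc_0<1$. The maximal interval is therefore $[0,\mathcal T]$. Finally, \eqref{Zdot} follows from Step 1, \eqref{Nsmall} and the smoothness of $U(q)$.
\end{proof}

\subsection{Families of dipoles travel along straight lines}
Let $U_0$ be the value of $|U(q)|$ for $|q|=L$. For a unit vector $e$, let $\varpi_e$ be the travelling pair with centre $0$, $|q|=L$ and velocity $U_0e$. The \emph{dipole} with parameters $(P,e,V,d)$ is the vorticity
\[
\frac V{U_0d}\,\varpi_e\Big(\frac{x-P}d\Big).
\]
On its own it travels with velocity $Ve$. Its $L^p$ norm is at most $CVd^{2/p-1}$.

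Let $V\ge1$ and $d\le1$. We rescale Lemma \ref{LemSurv}, with $d$ as unit of length and $V/U_0$ as unit of velocity. Thus $\|\cdot\|_t$ now refers to $B(Z(t),2Ld)$. Suppose that
\begin{equation}\label{weak}
\sup_{t\le1}\big(\|F\|_t+\|\nabla F\|_t\big)+\int_0^1\big(V\|\nabla F\|_t+V\|\nabla^2F\|_t+\|\partial_t\nabla F\|_t\big)\,dt\le\epsilon_0 .
\end{equation}
Then the lemma applies with $\mathcal T=V/(U_0d)$ and $\sigma=C\epsilon_0/\mathcal T$, provided that $\epsilon_0$ is a small absolute constant. It shows that the dipole stays in $B(Z(t),Ld)$ and that $|\dot Z-Ve|\le1$ on $[0,1]$. The same holds on any shorter interval on which \eqref{weak} holds.

\begin{lem}\label{LemFam}
There is $c_1>0$ with the following property. Put $r_j=2^{-j-5}$. Consider dipoles $(P_j,e_j,V_j,d_j)$, $1\le j\le n$, with $|P_j|\le23$, $V_j\ge1$ and $V_j^2d_j\le c_1r_j^4$. Assume that, for $j<k$,
\begin{equation}\label{admiss}
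(P_k+\R e_k)\cap B(P_j,r_j)=\emptyset,\qquad V_k\ge10^3(V_j+4)/r_j .
\end{equation}
Let $u^n$ be the solution of \eqref{Euler} on $[0,1]$ whose initial vorticity is the sum of these dipoles. Then $\|\omega^n\|_{L^1}\le1$, the $j$-th dipole stays in $B(Z_j(t),Ld_j)$, and $|\dot Z_j-V_je_j|\le1$.

If $d_n\to0$ with all other parameters fixed, then $u^n\to u^{n-1}$ in $C([0,1];L^2)$, and uniformly on $\{|x-Z_n(t)|\ge\delta\}$ for every $\delta>0$. Moreover $|u^n|\le CV_n$.
\end{lem}

\begin{proof}
We work on the maximal interval on which each dipole stays in the ball $B(Z_j,2Ld_j)$ and $|\dot Z_j-V_je_j|\le2$. For $j<k$,
\[
|P_k+V_kte_k-P_j|\ge\max\{r_j,V_kt-46\}\ge r_j(1+V_kt)/101 .
\]
By \eqref{admiss}, and for small $c_1$, the balls of the two dipoles are at distance at least $r_j(1+V_kt)/200$. Since $r_j$ decreases and $V_j$ increases with $j$, this lower bound also holds for $j>k$.

The $j$-th dipole has mass at most $CV_jd_j$. So all velocities induced by one dipole on another add up to at most $1$, and the particles of the $j$-th dipole move with speed at most $CV_j$. At distance $D$ from that dipole, its velocity field $F_j$ satisfies
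\[
|\nabla^lF_j|\le CV_jd_jD^{-1-l}\quad(l=0,1,2),\qquad|\partial_t\nabla F_j|\le CV_j^2d_jD^{-3}.
\]
For the $k$-th dipole and $F=\sum_{j\ne k}F_j$, the left side of \eqref{weak} is therefore at most $C\sum_jV_j^2d_jr_j^{-3}\le Cc_1$. If $c_1$ is small, then \eqref{weak} holds. This improves both bounds, so they hold on $[0,1]$.

The $n$-th dipole has zero circulation and is supported in $B(Z_n,Ld_n)$. Hence
\[
|F_n|\le CV_n\min\{1,d_n/|x-Z_n|\},\qquad\|F_n\|_{L^2}\le CV_nd_n .
\]
The vorticity of the first $n-1$ dipoles is bounded, has bounded support and has zero integral, uniformly in $d_n$. On its support $F_n\to0$ uniformly. So every weak limit of this vorticity solves \eqref{Euler} with the initial datum of $u^{n-1}$. By uniqueness, the corresponding velocity converges to $u^{n-1}$, uniformly and in $C([0,1];L^2)$. The bound $|u^n|\le CV_n$ follows from $\sum_jV_j\le2V_n$.
\end{proof}

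\subsection{Construction of the Cantor generations}
List the closed dyadic subsquares of $Q_0=[0,1]^2$ as $Q_0,Q_1,Q_2,\dots$, in order of non-increasing side length $\ell_n$. Then $\ell_n\ge2^{-n}$. Let $\pi(n)<n$ be the index of the parent of $Q_n$.

Start with $u^0=0$, $t_0=1$ and a closed disc $D_{0,0}\subset Q_0$. We shall choose dipoles as in Lemma \ref{LemFam}, with $|P_n|\ge17$ and $V_n\ge2^{n+3}$. Put $t_n=1/V_n$. We shall also choose closed discs $D_{n,0},\dots,D_{n,n}$ with the following properties.
\begin{enumerate}
\item[(C1)] The total area of these discs is at most $2^{-n}$, and every point of $D_{n,i}$ is within distance $2^{-i}-2^{-n-1}$ of $Q_i$.
\item[(C2)] Put $i'=i$ for $i<n$, and $n'=\pi(n)$. Every trajectory of $u^n$ which starts from $D_{n,i}$ at time $t_n$ stays in $B_4$ until time $t_{n-1}$, and then lies in the interior of $D_{n-1,i'}$. Its length on $[t_n,t_{n-1}]$ is less than $2^{-n-1}$ if $i<n$, and less than $C\ell_n$ if $i=n$.
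\end{enumerate}
The trajectories of $u^n$ are unique. By compactness, there is then $\epsilon_n\in(0,1)$ such that (C2) remains true for every continuous vector field within $\epsilon_n$ of $u^n$ on $[t_n,1]\times B_5$.

Suppose that stage $n-1$ is complete. Until time $t_{n-1}$, the first $n-1$ dipoles move by at most $2$, so they stay far from $B_5$. Thus
\begin{equation}\label{calm}
|u^{n-1}|\le1\ \text{ on }[0,t_{n-1}]\times B_5,\qquad\int_0^{t_{n-1}}\sup_{B_5}|u^{n-1}|\,dt\le2^{-n-2}.
\end{equation}
For $i<n$, let $O_i$ be the set of points at time $0$ which the flow of $u^{n-1}$ takes to the interior of $D_{n-1,i}$ at time $t_{n-1}$. It is open and nonempty.

Pick $a\in O_{\pi(n)}$. By (C1) and \eqref{calm}, we have $|a|\le3$ and $Q_n\subset B(a,6\ell_n)$. Comparing areas, we see that the directions $e$ for which the ray $\{a-se:s>0\}$ meets $Q_n$ form a set of measure at least $1/18$. The directions for which the line $a+\R e$ meets some $B(P_j,r_j)$ form a set of measure at most $\sum_jr_j\le1/32$. Choose $e_n=e$ in the first set and outside the second. Choose $b\in Q_n$ on the ray, and put
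\[
P_n=a-20e .
\]
For each $i<n$, pick a point $a_i\in O_i$ off the line $a+\R e$. Fix $\delta\le2^{-n-4}$ so that $B(a,4\delta)\subset O_{\pi(n)}$ and each $a_i$ is at distance at least $4\delta$ from the line.

Next fix $V=V_n$ so large that \eqref{admiss} holds and $V\ge10^3/\delta$. We also require that $50/V<t_{n-1}$, and that the new dipole is outside $B_{n+6}$ for $t\ge t_{n-1}$. It remains to choose $d=d_n$. Below, $o(1)$ refers to $d\to0$, and $Z=Z_n$. By Lemma \ref{LemFam} and \eqref{calm},
\begin{equation}\label{outside}
u^n=u^{n-1}+o(1)\ \text{ and }\ |u^n|\le2\qquad\text{for }t\le t_{n-1},\ x\in B_5,\ |x-Z(t)|\ge\delta/2 .
\end{equation}
A trajectory of $u^n$ which stays in this region is within $o(1)$ of a trajectory of $u^{n-1}$.

This applies to the particle starting from $a_i$ at time $0$. Until time $50/V$ it stays at distance at least $2\delta$ from $Z(t)$, and afterwards $Z(t)$ is far from $B_5$. For small $d$, this particle is therefore in the interior of $D_{n-1,i}$ at time $t_{n-1}$, and its path has length at most $2^{-n-2}+o(1)$. We take for $D_{n,i}$ a small disc about its position at time $t_n$.

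\subsection{The new dipole carries a particle from $b$ to $a$}
We still have to find $D_{n,n}$. The point $P_n+Vte$ passes through $b$ and $a$ at the times
\[
T_1=\frac{20-|a-b|}V>t_n,\qquad T_2=\frac{20}V .
\]
Use the moving coordinates $\alpha+i\beta=(x-Z(t))/e$, and consider the square $\{|\alpha|+|\beta|\le\delta\}$. Its boundary consists of the \emph{front}, where $|\beta|+\alpha=\delta$, and the \emph{rear}, where $|\beta|-\alpha=\delta$. The two meet at the corners $\pm i\delta$.

In the region \eqref{outside}, the velocity of a particle relative to $Z$ is within $3$ of $-Ve$. So $|\beta|+\alpha$ strictly decreases there, and $|\beta|-\alpha$ strictly increases. A particle placed at a point $x$ of the front at time $T_1$ therefore stays in the square until the first time $\tau(x)$ at which it lies on the rear. It then leaves at once. Consequently the set $\{\tau<T_2\}$ is open in the front, and $\tau$ is continuous on it. At the corners, $\tau=T_1$.

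We claim that $\tau(x)=T_2$ for some $x$. Suppose first that $\tau<T_2$ on the whole front. Let $c(t)$ be a particle of the dipole, so that $|c-Z|\le\delta/4$ for small $d$. Let $\gamma_x$ be the trajectory through $x$, and put
\[
H(x,t)=\frac{\gamma_x(s)-c(s)}{e},\qquad s=\min\{t,\tau(x)\},\quad t\in[T_1,T_2].
\]
This map is continuous. It never vanishes, because distinct trajectories of $u^n$ do not meet. At the two corners it does not depend on $t$. Hence the variation of $\arg H(\cdot,t)$, as $x$ runs along the front from $-i\delta$ to $i\delta$, does not depend on $t$ either. For $t=T_1$ the path stays within $\delta/4$ of the front, and the variation lies in $(\pi/2,3\pi/2)$. For $t=T_2$ it stays within $\delta/4$ of the rear, and the variation lies in $(-3\pi/2,-\pi/2)$. This is a contradiction. So $\{\tau<T_2\}$ is a nonempty, open, proper subset of the front. At any of its boundary points we have $\tau=T_2$, which proves the claim.

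Consider the trajectory $\gamma_x$ with $\tau(x)=T_2$. By the monotonicity of $|\beta|\pm\alpha$, it lies outside the square before $T_1$ and after $T_2$, so \eqref{outside} applies at those times. In particular $\gamma_x(t_n)$ is within $2\delta$ of $b\in Q_n$, and $\gamma_x(T_2)$ is within $2\delta$ of $a$. After $T_2$, the curve is within $o(1)$ of a trajectory of $u^{n-1}$ which starts from $B(a,3\delta)$ at time $0$. For small $d$, the point $\gamma_x(t_{n-1})$ therefore lies in the interior of $D_{n-1,\pi(n)}$.

On $[T_1,T_2]$, which has length at most $6\ell_n/V$, the speed is at most $CV$. The rest of the path has length at most $2^{-n-2}+o(1)$. We take for $D_{n,n}$ a small disc about $\gamma_x(t_n)$. If all discs are small enough, then (C1) and (C2) hold.

The argument works for every sufficiently small $d$. Denote the initial vorticity of the new dipole by $\omega_{0,n}$. We fix $d_n$ so that, in addition,
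\begin{equation}\label{choice}
\begin{gathered}
\|u^n-u^{n-1}\|_{C([0,1];L^2)}+\|\omega_{0,n}\|_{L^1\cap L^{2-1/n}}+\int\Theta(|\omega_{0,n}|)\le2^{-n},\\
|u^n-u^{n-1}|\le2^{-n}\min\{1,\epsilon_1,\dots,\epsilon_{n-1}\}\quad\text{on }[t_{n-1},1]\times B_{n+5}.
\end{gathered}
\end{equation}
This is possible by Lemma \ref{LemFam} and the hypothesis on $\Theta$, since
\[
\int\Theta(|\omega_{0,n}|)=2\pi\Big(\frac{V}{U_0}\Big)^2\,\frac{\Theta(s)}{s^2}\qquad\text{with }s=\frac V{U_0d}.
\]
The induction is complete.

\subsection{The limit is a Lagrangian solution}
The dipoles have disjoint supports in $B_{24}$. By \eqref{choice}, $\omega_0=\sum_n\omega_{0,n}$ belongs to $L^p$ for all $1\le p<2$, and $\int\Theta(|\omega_0|)<\infty$. The velocities $u^n$ converge in $C([0,1];L^2)$ to a field $u$, which therefore solves the Euler equations and conserves the energy. Its vorticity is bounded in $L^p$ for $p<2$. By the stability theorem of \cite{DL}, $\omega^n$ converges to the Lagrangian solution \eqref{Lag}.

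The convergence $u^n\to u$ is also locally uniform on $(0,1]\times\R^2$. In every approximation, the $n$-th dipole is outside $B_{n+6}$ for $t\ge t_{n-1}$. So $\omega$ is locally bounded for $t>0$, and $u$ is continuous and locally log-Lipschitz there.

Fix $t>0$ and $R>0$, and take $n$ so large that the $n$-th dipole is outside $B_R$ at time $t$. Lower semicontinuity gives
\[
\int_{B_R}|\omega(t)|\le\|\omega_0\|_{L^1}-\|\omega_{0,n}\|_{L^1}<\|\omega(t)\|_{L^1}.
\]
Thus the support of $\omega(t)$ is unbounded.

\subsection{Every point of the square is carried to a null set}
By \eqref{choice} and the definition of $\epsilon_n$, property (C2) holds for $u$ at every stage. Let $E_{n,i}$ be the image of $D_{n,i}$ under the flow of $u$ from time $t_n$ to time $1$. These sets are compact, and $E_{n,i}\subset E_{n-1,i'}$. Put
\[
E=\bigcap_{n\ge0}\ \bigcup_{i=0}^nE_{n,i}.
\]
The flow preserves area, so $E$ is a compact null set by (C1).

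Given $x\in Q_0$, choose squares $Q_{i_0}\supset Q_{i_1}\supset\cdots$ containing $x$, one in each dyadic generation. Let $i(n)$ be the largest $i_k$ with $i_k\le n$. The sets $E_{n,i(n)}$ are nested and nonempty, so they have a common point, which belongs to $E$. The backward trajectory $\gamma$ through this point at time $1$ is defined on $(0,1]$ and satisfies $\gamma(t_n)\in D_{n,i(n)}$ for all $n$. By (C2), its length is at most
\[
\sum_n2^{-n-1}+C\sum_k\ell_{i_k}<\infty .
\]
Hence $\gamma$ extends to an absolutely continuous curve on $[0,1]$, and $\gamma(0)=x$ by (C1). It is a trajectory from $x$ to $E$.

Finally, $X_1$ preserves measure, so $X_1(x)\notin E$ for almost every $x$. For almost every $x\in Q_0$, the curves $\gamma$ and $t\mapsto X_t(x)$ are therefore two different trajectories starting from $x$. \qed

\begin{thebibliography}{99}

\bibitem{ACJQ} K. Abe, K. Choi, I.-J. Jeong, G. Qin, \emph{Lamb dipole stability without sign condition}, arXiv:2609.33578.

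\bibitem{ABRV} L. Ambrosio, S. Bianchini, F. Renzi, F. Vitillaro, \emph{Non-branching properties of regular Lagrangian flows and well posedness of the continuity equation in the class of nonnegative solutions}, arXiv:2610.17129.

\bibitem{BCD} E. Bru\`e, M. Colombo, C. De Lellis, \emph{Positive solutions of transport equations and classical nonuniqueness of characteristic curves}, Arch. Ration. Mech. Anal. 240 (2021).

\bibitem{BCK} E. Bru\`e, M. Colombo, A. Kumar, \emph{Flexibility of two-dimensional Euler flows with integrable vorticity}, arXiv:2408.07934.

\bibitem{BLN} G. R. Burton, M. C. Lopes Filho, H. J. Nussenzveig Lopes, \emph{Nonlinear stability for steady vortex pairs}, Comm. Math. Phys. 324 (2013).

\bibitem{CC} L. Caravenna, G. Crippa, \emph{A directional Lipschitz extension lemma, with applications to uniqueness and Lagrangianity for the continuity equation}, Comm. Partial Differential Equations 46 (2021).

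\bibitem{Ch} H. Choi, \emph{Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity}, arXiv:2610.37653.

\bibitem{Co} M. P. Coiculescu, \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$}, Parts I and II, arXiv:2610.30655 and arXiv:2611.10211.

\bibitem{CS} R. Colombo, M. Sorella, \emph{On the optimal uniqueness of signed solutions for the continuity equation with Sobolev velocity fields}, arXiv:2612.02149.

\bibitem{DL} R. J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).

\bibitem{DM} R. J. DiPerna, A. J. Majda, \emph{Concentrations in regularizations for 2-D incompressible flow}, Comm. Pure Appl. Math. 40 (1987).

\bibitem{DMi} O. Dom\'inguez, M. Milman, \emph{A sharp stability criterion for Euler equations via sparseness}, Anal. PDE 19 (2026).

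\bibitem{DS} O. Dom\'inguez, D. Spector, \emph{A sparse resolution of the DiPerna--Majda gap problem for 2D Euler equations}, arXiv:2409.02344.

\bibitem{Ga} L. Galeati, \emph{Almost-everywhere uniqueness of Lagrangian trajectories for 3D Navier--Stokes revisited}, arXiv:2406.12788.

\bibitem{HM} T. Hmidi, J. Mateu, \emph{Existence of corotating and counter-rotating vortex pairs for active scalar equations}, Comm. Math. Phys. 350 (2017).

\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song, W. Zhang, \emph{Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.

\bibitem{HLN} J. Hounie, M. C. Lopes Filho, H. J. Nussenzveig Lopes, \emph{Bounds on the dispersion of vorticity in 2D incompressible, inviscid flows with a priori unbounded velocity}, SIAM J. Math. Anal. 31 (1999).

\bibitem{ISG} D. Iftimie, T. C. Sideris, P. Gamblin, \emph{On the evolution of compactly supported planar vorticity}, Comm. Partial Differential Equations 24 (1999).

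\bibitem{Ka} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. 8 (1983).

\bibitem{Ku} A. Kumar, \emph{Nonuniqueness of trajectories on a set of full measure for Sobolev vector fields}, Arch. Ration. Mech. Anal. 248 (2024).

\bibitem{LMN} M. C. Lopes Filho, A. L. Mazzucato, H. J. Nussenzveig Lopes, \emph{Weak solutions, renormalized solutions and enstrophy defects in 2D turbulence}, Arch. Ration. Mech. Anal. 179 (2006).

\bibitem{LN} M. C. Lopes Filho, H. J. Nussenzveig Lopes, \emph{An extension of Marchioro's bound on the growth of a vortex patch to flows with $L^p$ vorticity}, SIAM J. Math. Anal. 29 (1998).

\bibitem{LRZ} H. L\"u, M. R\"ockner, X. Zhu, \emph{Non-uniqueness of (stochastic) Lagrangian trajectories for Euler equations}, arXiv:2504.16687.

\bibitem{Ma} C. Marchioro, \emph{Bounds on the growth of the support of a vortex patch}, Comm. Math. Phys. 164 (1994).

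\bibitem{Me} D. Meyer, \emph{Long time confinement of multiple concentrated vortices}, preprint, 2025.

\bibitem{PS} J. Pitcho, M. Sorella, \emph{Almost everywhere nonuniqueness of integral curves for divergence-free Sobolev vector fields}, SIAM J. Math. Anal. 55 (2023).

\bibitem{RS} J. C. Robinson, W. Sadowski, \emph{Almost-everywhere uniqueness of Lagrangian trajectories for suitable weak solutions of the three-dimensional Navier--Stokes equations}, Nonlinearity 22 (2009).

\bibitem{WP} Y. H. Wan, M. Pulvirenti, \emph{Nonlinear stability of circular vortex patches}, Comm. Math. Phys. 99 (1985).

\bibitem{Yu} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).

\end{thebibliography}

\end{document}
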